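\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\oW}{\overline W}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Gaps for $C^1$ potentials]{On the formation of gaps for quasi-periodic Schr\"odinger equations with $C^1$ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

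\begin{abstract}
We study the operators
$[H_x\varphi](n)=-\varphi(n-1)-\varphi(n+1)+V(x+n\omega)\varphi(n)$ on $\ell^2(\Z)$. For every irrational $\omega$ and every $V\in C^1(\T)$ we prove that the Lyapunov exponent vanishes on the interior of the spectrum. In particular, the spectrum is a Cantor set in the regime of positive Lyapunov exponents. For general potentials this was known only in the analytic category. The regularity is sharp: we construct Lipschitz potentials whose spectrum contains an interval although the Lyapunov exponent is uniformly positive. The proof rests on the time average of $\partial_xH_x$. It defines a density on the energy axis which we show to be an even integer at almost every energy with positive Lyapunov exponent. Resonances between eigenvalues of opposite slopes force this integer to drop.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

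The purpose of this work is to determine how much regularity of the potential is needed for a dense set of gaps to form in the spectrum of
\begin{equation}\label{eq:H}
[H_x\varphi](n)=-\varphi(n-1)-\varphi(n+1)+V(x+n\omega)\varphi(n).
\end{equation}
Here $V$ is a continuous real function on $\T=\R/\Z$, and $\omega$ is irrational, with convergents $p_j/q_j$. The spectrum $\Sigma$ of $H_x$ is independent of $x$ and has no isolated points. The Lyapunov exponent is
\begin{equation}\label{eq:L}
L(E)=\inf_{n\ge1}\frac1n\int_\T\log\Big\|\prod_{m=n}^{1}\begin{bmatrix}V(x+m\omega)-E&-1\\1&0\end{bmatrix}\Big\|\,dx .
\end{equation}

The basic mechanism of gap formation was found by Sinai~\cite{Sin}. Two eigenvalues which move in opposite directions as $x$ varies cannot cross, and their repulsion leaves a gap. Sinai treated cosine-like $C^2$ potentials at large coupling and Diophantine frequencies; see also \cite{WZ,FV,GWX}. For the cosine itself, Cantor spectrum at all irrational frequencies is due to Avila and Jitomirskaya~\cite{AJ}, following Puig~\cite{Pui} and others. For generic continuous $V$ it is due to Avila, Bochi and Damanik~\cite{ABD}.

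Goldstein and Schlag~\cite{GS} turned Sinai's picture into a non-perturbative theorem. For analytic $V$ they proved that the spectrum is a Cantor set where $L>0$, provided $\omega$ obeys a strong Diophantine condition and avoids a set of Hausdorff dimension zero. Recently Ge, Jitomirskaya and You~\cite{GJY2}, extending their work~\cite{GJY1}, obtained this for analytic $V$ and all irrational $\omega$. Han, Schlag and Yang~\cite{HSY} gave another proof for Diophantine $\omega$. These arguments depend on analyticity through large deviation estimates, Avila's acceleration~\cite{Avi}, or the dual cocycle. Without analyticity, $L$ need not even be continuous in $E$, see~\cite{XZ}. We show that one continuous derivative is nevertheless enough.

\begin{theorem}\label{th:main}
Let $\omega$ be irrational and $V\in C^1(\T,\R)$. Then $L(E)=0$ at every interior point $E$ of $\Sigma$. In particular, $\{E\in\Sigma:L(E)>0\}$ is nowhere dense, and if $L>0$ on a dense subset of $(E',E'')$, then $\Sigma\cap(E',E'')$ is empty or a Cantor set.
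\end{theorem}

By Kotani theory~\cite{Sim} it follows that, for a.e.\ $x$, the spectrum of $H_x$ is purely absolutely continuous on the interior of $\Sigma$. Intervals with $L=0$ do occur: trivially for constant $V$, and for small nonconstant analytic $V$ according to an announcement of Argentieri and Avila reported in~\cite{GJY2}. The theorem fails for several frequencies~\cite{GSV}, and one cannot assert that all gaps are open~\cite{LWWZ}. Our second result shows that the regularity cannot be lowered from $C^1$ to Lipschitz.

\begin{theorem}\label{th:lip}
Suppose that $q_{j+1}\ge q_j^{100}$ for all large $j$. Then there is a Lipschitz function $V$ such that $[-1,1]\subset\Sigma$ and $L(E)\ge1$ for all $E\in\R$.
\end{theorem}

These frequencies are dense. They include Liouville numbers as well as numbers with $\dist(n\omega,\Z)\ge cn^{-100}$. We do not know whether such examples exist for every irrational $\omega$. We also note that, unlike \cite{GS}, our proof of Theorem~\ref{th:main} gives no bound on the size of the gaps.

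In \cite{GS} a resonance first produces a {\em pre-gap}, which other eigenvalues may still cover. The process ends in a gap because each pre-gap lowers the number of zeros per site of the Dirichlet determinants near the real axis. We need a real-variable substitute for this number. Let $W_x=\partial_xH_x$ be the operator of multiplication by $V'(x+n\omega)$, and put
\begin{equation}\label{eq:defs}
\oW=\lim_{T\to\infty}\frac1T\int_0^Te^{isH}We^{-isH}\,ds,\qquad
\mathcal V(B)=\int_\T\big\la\delta_0,|\oW_x|\,1_B(H_x)\delta_0\big\ra\,dx .
\end{equation}
The limit is explained in Section~\ref{sec:tools}. Let $\kappa$ be the density of the absolutely continuous part of the measure $\mathcal V$. Informally, $\kappa(E)$ is the number of times per lattice site that an eigenvalue passes through $E$ while $x$ goes around the circle.

\begin{theorem}\label{th:quant}
Let $\omega$ be irrational and $V\in C^1(\T,\R)$. Then $\kappa(E)\in\{2,4,6,\dots\}$ for a.e.\ $E\in\Sigma$ with $L(E)>0$. In particular,
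$\mes\{E\in\Sigma:L(E)>0\}\le\frac12\int_\T|V'|$.
\end{theorem}

Here is the strategy for Theorem~\ref{th:main}. Suppose that $L>0$ on a subset of positive measure of an interval in $\Sigma$, and let $k$ be the least essential value of $\kappa$ on that subset. This imitates the choice of minimal acceleration in \cite{GJY2,HSY}. In Section~\ref{sec:blow} we magnify phase and energy by a denominator $q$ of $\omega$, around a typical energy with $\kappa=k$. The eigenvalue graphs become straight lines. Up to translation there are $k$ of them, half increasing and half decreasing. In Section~\ref{sec:pair} we arrange that two lines of opposite slopes belong to states at distance $o(q)$. The corresponding eigenvalues are then split by at least $e^{-o(q)}$, while the coupling to the rest of the lattice is $O(e^{-cq})$, see Section~\ref{sec:decay}. A comparison of this type goes back to \cite{FSW} and is also central in \cite{GS,GJY2,HSY}. It reduces the problem to matrices of bounded size, for which Section~\ref{sec:pregap} produces a pre-gap. The average of $\kappa$ over the pre-gap is less than $k$, and this contradiction finishes the proof in Section~\ref{sec:proof}. Section~\ref{sec:lip} proves Theorem~\ref{th:lip} and is independent of the rest.

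\section{The basic tools}\label{sec:tools}

This section collects the facts on which the later arguments rest. Until Section~\ref{sec:lip} we assume $V\in C^1$. For standard material on ergodic and periodic operators we refer to~\cite{DF}. A superscript $\Lambda$ denotes the Dirichlet restriction to an interval $\Lambda\subset\Z$. Its eigenvalues are simple.

\medskip\noindent{\em (a) The trace and the averaged velocity}

\smallskip
The bounded measurable families $A=(A_x)$ with $A_{x+\omega}(m,n)=A_x(m+1,n+1)$ form a von Neumann algebra with the finite trace $\tau(A)=\int_\T A_x(0,0)\,dx$. We write $\|A\|_2^2=\tau(A^*A)$ and $P_{E,r}=1_{[E-r,E+r]}(H)$. The density of states measure $N(B)=\tau(1_B(H))$ has no atoms, and $N'$ denotes the density of its absolutely continuous part.

Let $W^{(T)}$ be the time average in \eqref{eq:defs}. By the mean ergodic theorem it converges in $\|\cdot\|_2$. The limit $\oW$ is self-adjoint, commutes with $H$, has norm at most $\|W\|=\max|V'|$, and satisfies
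\begin{equation}\label{eq:condexp}
\tau(Z\oW)=\tau(ZW)\qquad\text{whenever $Z$ commutes with $H$.}
\end{equation}
Taking $Z=\operatorname{sgn}\oW$ gives $\int\kappa\le\mathcal V(\R)\le\int|V'|$. Since $(m+1)\tau(WH^m)=\tau(\partial_xH^{m+1})=0$, we also have
\begin{equation}\label{eq:flow}
\tau(Wf(H))=0\qquad\text{for continuous } f.
\end{equation}

\begin{lemma}\label{lem:diag}
For a.e.\ $E$ one has $\|P_{E,r}(W-\oW)P_{E,r}\|_2^2=o(r)$ as $r\to0$.
\end{lemma}

\begin{proof}
The measures $\mu_T(B)=\|(W^{(T)}-\oW)1_B(H)\|_2^2$ have total mass tending to zero. Hence, for a.e.\ $E$, the derivatives $\mu_T'(E)$, $T=1,2,\dots$, exist and have infimum zero. Since $\|P_{E,r}(W-W^{(T)})P_{E,r}\|\le2Tr\|W\|$, the quantity in question is at most $2\mu_T([E-r,E+r])+8T^2r^2\|W\|^2$.
\end{proof}

\medskip\noindent{\em (b) Good sites and regular sets of energies}

\smallskip
Let $M\ge1$. A site $s$ is {\em $M$-good} for $(x,E)$ if $H_xu=Eu$ has real solutions $u_\pm$ with
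\[
u_\pm(s)=1,\qquad |u_\pm(s\pm n)|\le Me^{-n/M}\ \ (n\ge0),\qquad |u_+(s+1)-u_-(s+1)|\ge1/M .
\]
A bond $\{s,s+1\}$ is good if both of its ends are. Gluing $u_-$ and $u_+$ at a good site gives a vector $g_s$ with
\begin{equation}\label{eq:gs}
(H_x-E)g_s=\delta_s,\qquad |g_s(n)|\le M^2e^{-|n-s|/M}.
\end{equation}
For a.e.\ $(x,E)$ with $L(E)>0$, the site $0$ is $M$-good for some $M$. This is the familiar argument behind the Simon--Wolff criterion~\cite{SW}. Oseledets' theorem provides solutions decaying exponentially at either end. If $0$ is not good for any $M$, then $E$ is an eigenvalue of $H_x$ or of one of two half-line restrictions. For each $x$ this excludes only countably many $E$.

\begin{defi}\label{def:reg}
A compact set $K\subset\{L>0\}$ is {\em regular} if the following limits hold uniformly in $E\in K$.
\begin{enumerate}
\item As $r\to0$, both $r^{-1}N([E,E+r])$ and $r^{-1}N([E-r,E])$ tend to $N'(E)<\infty$. The same holds for $\mathcal V$ and $\kappa$.
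\item As $r\to0$, $r^{-1}\|P_{E,r}(W-\oW)P_{E,r}\|_2^2\to0$.
\item As $M\to\infty$, $\mes\{x: 0\text{ is not $M$-good for }(x,E)\}\to0$.
\end{enumerate}
\end{defi}

By Egorov's theorem, every subset of $\{L>0\}$ of positive measure contains a regular set of positive measure. On a regular set $N'$ and $\kappa$ are continuous, and
\begin{equation}\label{eq:wegner}
N([E-r,E+r])\le Cr\qquad(E\in K,\ r>0).
\end{equation}

\medskip\noindent{\em (c) The lattice of returns}

\smallskip
For a denominator $q=q_j$ let $\Gamma_q=\{(q(m-n\omega),n/q):m,n\in\Z\}$. The pairs $(m,n)=(p_j,q_j)$ and $(p_{j-1},q_{j-1})$ give a basis with determinant $\pm1$ and entries in $[-1,1]$. For any $x_0$, the map $(t,n/q)\mapsto x_0+t/q+n\omega$ identifies $(\R\times q^{-1}\Z)/\Gamma_q$ with $\T$. Thus, if $D_q$ is a translate of the half-open parallelogram spanned by the basis,
\begin{equation}\label{eq:unfold}
q\,\tau(A)=\int_\R\ \sum_{n:\,(t,n/q)\in D_q}A_{x_0+t/q}(n,n)\,dt .
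\end{equation}
For the same reason, a shift of $\Z$ carries any given phase and site to a phase $x_0+t/q$ and a site $n$ with $|t|,|n|/q\le2$.

\medskip\noindent{\em (d) Separation of eigenvalues}

\smallskip
The next lemma is essentially \cite[Lemma 4.1]{FSW}.

\begin{lemma}\label{lem:sep}
Let $u,\tilde u$ be real orthonormal eigenvectors of $H_x^\Lambda$ with eigenvalues $\lambda,\tilde\lambda$. If both have norm at most $1/2$ outside an interval $\Lambda'\subset\Lambda$, then $|\lambda-\tilde\lambda|\ge e^{-C|\Lambda'|}$, where $C=C(V)$.
\end{lemma}

\begin{proof}
Let $\delta=|\lambda-\tilde\lambda|\le1$. By summation by parts, the Wronskian of $u$ and $\tilde u$ is everywhere at most $\delta$ in modulus. Hence some unit linear combination $\varphi$ has size at most $\sqrt\delta$ at two consecutive sites at the left end of $\Lambda'$. As $\|(H_x^\Lambda-\lambda)\varphi\|\le\delta$, the recursion gives $|\varphi|\le C^{|\Lambda'|}\sqrt\delta$ on $\Lambda'$. But $\|1_{\Lambda'}\varphi\|^2\ge1/2$.
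\end{proof}

\medskip\noindent{\em (e) Energies with zero Lyapunov exponent}

\smallskip
By Kotani theory \cite{Sim,DF}, for a.e.\ $x$ and a.e.\ $E$ with $L(E)=0$, the two Weyl solutions at $E+i0$ are, up to scalar factors, a linearly independent pair $u,\bar u$. The Green function then satisfies $\im G(n,n)=|u(n)|^2/|w|$, where the Wronskian obeys $|w|\le|u(n)|^2+|u(n+1)|^2$. Consequently, for a.e.\ $x$, every $n$ and every interval $J$,
\begin{equation}\label{eq:kotani}
\mes\big(J\cap\{L=0\}\big)\le\pi\big(\|1_J(H_x)\delta_n\|^2+\|1_J(H_x)\delta_{n+1}\|^2\big).
\end{equation}

\section{Segments of eigenvalue graphs near a typical energy}\label{sec:blow}

We now show that near a regular set the eigenvalue graphs, viewed at scale $1/q$, are straight lines attached to localized states. These lines play the role of the regular segments of~\cite{GS}.

Let $K$ be regular, let $q\to\infty$ run through a sequence of denominators, and let $E_q\in K$. All limits refer to $q\to\infty$, and we pass to subsequences freely. Thus $E_q\to E_\infty\in K$, and the bases of $\Gamma_q$ converge to a basis of a lattice $\Gamma$. Given phases $x_q$, put
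\[
h=q(H-E_q),\qquad h_t=q(H_{x_q+t/q}-E_q).
\]
Since $V'$ is uniformly continuous, $W_{x_q+t/q}=W_{x_q}+o(1)$ in norm for bounded $t$. We therefore suppress the phase in $W$, and we have $h_t=h_0+tW+o(1)$.

\begin{prop}\label{prop:blow}
Along a subsequence there are phases $x_q$, an at most countable family of heights $y_a\in\R$ and lines $\ell_a(t)=e_a+v_at$, and real vectors $\psi_a$ depending on $q$, with the following properties.
\begin{enumerate}
\item Every bounded set contains $(y_a,e_a)$ for only finitely many $a$. Any finitely many $\psi_a$ are orthonormal for large $q$. The vector $\psi_a$ is supported within distance $o(q)$ of $y_aq$, and $\la\psi_a,W\psi_b\ra\to v_a\delta_{ab}$.
\item If $y'<y''$ are not among the $y_a$, there are intervals $\Lambda$ with endpoints $y'q+o(q)$ and $y''q+o(q)$ such that for $f\in C_c^\infty(\R)$ both $1_\Lambda f(h_t)$ and $f(h_t^\Lambda)$ are equal to
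\[
\sum_{y'<y_a<y''}f(\ell_a(t))\,\psi_a\psi_a^*+o(1)
\]
in trace norm, locally uniformly in $t$.
\item There are constants $M_j$, $j\ge1$, such that at most $q/(4j)$ sites of $[-jq,jq]$ fail to be $M_j$-good for $(x_q,E_q)$.
\end{enumerate}
\end{prop}

We call these data a {\em blow-up} with centers $E_q$, and the intervals in (2) {\em boxes}.

\begin{proof}
{\em Choice of the phase.} Let $\chi_j$ be the indicator of $[-jq,jq]$. By \eqref{eq:wegner} and Definition~\ref{def:reg}(2), the functions of $x$
\begin{equation}\label{eq:two}
\tr\big(\chi_j(1+h^2)^{-1}\big),\qquad \|\chi_jP_{E_q,j/q}(W-\oW)P_{E_q,j/q}\|_{HS}^2
\end{equation}
have mean $O(j)$ and $o(1)$, respectively, for fixed $j$. Choose $M_j$ so that the mean number of sites in $[-jq,jq]$ which are not $M_j$-good is at most $2^{-j-2}q/(4j)$. By Chebyshev's inequality there is a set of phases of measure at least $1/4$ on which, for every $j$, these three quantities are at most $2^{j+2}$ times their means. Take $x_q$ in this set, with $\oW_{x_q}$ commuting with $H_{x_q}$ and of norm at most $\|W\|$. This gives (3).

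{\em Decoupling.} Let $J\to\infty$ so slowly that $(JM)^{20}\le q$, where $M=M_J$. By (3) we can choose $M$-good bonds, called cuts, spread over all of $[-Jq,Jq]$ with spacing between $q/J$ and $3q/J$. There are $O(J^2)$ cuts. Let $h_t^{\mathcal C}$ be obtained from $h_t$ by deleting the hopping terms across a subset $\mathcal C$ of the cuts.

Let $s$ be an end of a cut. There is a vector $g$ with
\[
\|g\|\le2M^3,\qquad \|q^{-1}h_0^{\mathcal C}g-\delta_s\|\le q^{-1}.
\]
Indeed, if that cut is not in $\mathcal C$, take $g_s$ from \eqref{eq:gs}. If it is in $\mathcal C$ and equals $\{s-1,s\}$, take $u_+1_{[s,\infty)}$ with $u_+(s-1)=1$. The case $\{s,s+1\}$ is symmetric. The other cuts produce an error $O(M^3e^{-q/(JM)})$.

Since $(h_t^{\mathcal C}\pm i)^{-1}h_0^{\mathcal C}$ is bounded for bounded $t$, we get $\|(h_t^{\mathcal C}\pm i)^{-1}\delta_s\|\le CM^3/q$. The resolvent identity now shows that $(h_t^{\mathcal C}-i)^{-1}-(h_t-i)^{-1}$ has trace norm at most $CJ^2q(M^3/q)^2=o(1)$. A function $f\in C_c^\infty$ is a smooth function of the Cayley transform. Expanding it in a Fourier series, we obtain
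\begin{equation}\label{eq:decouple}
f(h_t^{\mathcal C})-f(h_t)\to0\quad\text{in trace norm},
\end{equation}
uniformly in $\mathcal C$ and locally uniformly in $t$.

{\em The vectors $\psi_a$.} Let $\tilde h_t$ be the operator with all cuts made. Its finite blocks have length $o(q)$. To each normalized eigenvector of a finite block of $\tilde h_0$ attach the point $(y,e)$, where $yq$ is the left end of the block and $e$ is the eigenvalue. By the first bound in \eqref{eq:two} and the resolvent comparison above, $\sum_{|y|\le j}(1+e^2)^{-1}$ stays bounded for each $j$. Along a subsequence these points therefore converge, with multiplicity, to a locally finite family $(y_a,e_a)$. Let $\psi_a$ be the corresponding eigenvectors. We may assume that $S_{ab}=\lim\la\psi_a,W\psi_b\ra$ exists for all $a,b$.

Clearly $S_{ab}=0$ if $y_a\ne y_b$. By \eqref{eq:decouple}, $f(h_0)\psi_a=f(e_a)\psi_a+o(1)$. Hence the second bound in \eqref{eq:two}, with $j$ large, gives $S_{ab}=\lim\la\psi_a,\oW_{x_q}\psi_b\ra$. Since $\oW_{x_q}$ commutes with $f(h_0)$, it follows that $S_{ab}=0$ if $e_a\ne e_b$. We diagonalize $S$ by a fixed orthogonal matrix in each finite group of indices with the same $(y_a,e_a)$. This gives (1), and still $(\tilde h_0-e_a)\psi_a\to0$.

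{\em Dependence on $t$.} Take for $\Lambda$ a union of consecutive blocks with the required endpoints. Let $R>0$ differ from all $|e_a|$, and let $\Pi_R$ be the spectral projection of $\tilde h_0^\Lambda$ for $[-R,R]$. For large $q$ it is the sum of the $\psi_a\psi_a^*$ with $y'<y_a<y''$ and $|e_a|<R$. Boundedness of $(\tilde h_t-i)^{-1}\tilde h_0$ implies
\begin{equation}\label{eq:high}
\|(\tilde h_t-i)^{-1}(1_\Lambda-\Pi_R)\|\le C/R .
\end{equation}
For $y'<y_a<y''$ we have $(\tilde h_t-\ell_a(t))\psi_a=t(W-v_a)\psi_a+o(1)$, and $\Pi_R(W-v_a)\psi_a\to0$ for each $R$. So \eqref{eq:high} yields $(\tilde h_t-i)^{-1}(\tilde h_t-\ell_a(t))\psi_a\to0$. As $|f(\lambda)-f(\ell)|\le C|\lambda-\ell|/|\lambda-i|$ for bounded $\ell$, we conclude that $f(\tilde h_t)\psi_a=f(\ell_a(t))\psi_a+o(1)$.

Using \eqref{eq:high} once more, we see that $1_\Lambda f(\tilde h_t)$ has the form stated in (2) with an error $o(1)$ in operator norm. Its rank is bounded, by the min-max principle and $\|\tilde h_t-\tilde h_0\|\le C$. So the error is $o(1)$ in trace norm. Now apply \eqref{eq:decouple} twice: with all cuts, and with only the two cuts bounding $\Lambda$.
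\end{proof}

Next we express traces through the lines. A {\em cell} is a translate $D$ of the parallelogram spanned by the basis of $\Gamma$, none of whose vertices lies at a height $y_a$. A function $\chi$ on $\T$ is identified with multiplication by $\chi(x+n\omega)$. Suppose that the functions $\chi=\chi_q$ are uniformly bounded, and that
\[
\chi(x_q+t/q+n\omega)=\chi_\infty(t,n/q)+o(1)
\]
uniformly for bounded $t$ and $n/q$, with $\chi_\infty$ continuous.

\begin{lemma}\label{lem:trace}
For every cell $D$, continuous $\phi$ and $f\in C_c^\infty$,
\[
q\,\tau\big(\chi\,\phi(\oW)f(h)\big)\to\sum_a\phi(v_a)\int_{\{t:\,(t,y_a)\in D\}}\chi_\infty(t,y_a)f(\ell_a(t))\,dt .
\]
Moreover, $q\,\tau(\chi Wf(h))$ and $q\,\tau(\chi\oW f(h))$ have the same limit.
\end{lemma}

\begin{proof}
Since $q\,\tau(|f(h)|)\le C$, it suffices to take $\phi(v)=v^m$. Let $g\in C_c^\infty$ equal $1$ on the support of $f$, and put $B=g(h)Wg(h)$. By regularity $\|B-g(h)^2\oW\|_2=o(q^{-1/2})$, while $\|f(h)\|_2=O(q^{-1/2})$. So we may replace $\oW^m$ by $B^m$. At the phase $x_q+t/q$, Proposition~\ref{prop:blow} gives
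\begin{equation}\label{eq:Bm}
1_\Lambda B^mf(h_t)=\sum_{y'<y_a<y''}v_a^mf(\ell_a(t))\,\psi_a\psi_a^*+o(1)
\end{equation}
in trace norm. Insert this into \eqref{eq:unfold}, with $D_q\to D$ and a large box, and use bounded convergence. The trace containing $W$ is computed in the same way.
\end{proof}

\begin{cor}\label{cor:count}
In every blow-up $|v_a|\ge v_0:=(1+\max_KN')^{-1}$. Define the {\em resonant points at level $e$} by $z_a(e)=((e-e_a)/v_a,\,y_a)$. They form a locally finite family, and:
\begin{enumerate}
\item The family of points $z_a(e)$, marked with the slopes $v_a$, is invariant under $\Gamma$.
\item If no $z_a(e)$ lies on the boundary of a cell $D$, then $z_a(e)\in D$ for exactly $\kappa(E_\infty)$ indices $a$. Half of them have $v_a>0$.
\item If $K\subset\Sigma$, then $\kappa(E_\infty)\ge2$.
\end{enumerate}
\end{cor}

\begin{proof}
Use Lemma~\ref{lem:trace} with $\chi=1$. For $\phi=1$ the left side tends to $N'(E_\infty)\int f$. Take a cell around $(0,y_a)$ and let $f\ge0$ concentrate at $e_a$. This shows $v_a\ne0$ and $1/|v_a|\le N'(E_\infty)$. Local finiteness follows from $|v_a|\le\|W\|$.

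If $(s,n/q)\in\Gamma_q$, then the operators at $t+s$ are the translates by $n$ sites of those at $t$. The diagonal entries of the operators \eqref{eq:Bm} determine, in the limit, the family $(y_a,\ell_a(t),v_a)$. This proves (1).

For $\phi(v)=|v|$ the lemma reads $\kappa(E_\infty)\int f=\int f(e)\,\#\{a:z_a(e)\in D\}\,de$. For $\phi(v)=v$ the count is weighted by $\operatorname{sgn}v_a$, and the result is zero by \eqref{eq:flow}. Both counts are locally constant at a level as in (2), which proves (2).

For (3) it is enough to show that there is at least one line. Take a unit vector $u$ with $\|(H_x-E_q)u\|\le1/q$, and let $\theta_m(n)=\max(1-|n-m|/q,0)$. Then $\sum_m\|\theta_mu\|^2\ge cq$ and $\sum_m\|(H_x-E_q)\theta_mu\|^2\le C/q$. Choosing a suitable $m$ and shifting, we find a bounded $t$ and a unit vector $\varphi$ supported in $[-3q,3q]$ with $\|h_t\varphi\|\le C$. So $\la\varphi,f(h_t)\varphi\ra\ge1/2$ for some fixed $f\in C_c^\infty$, and the sum in Proposition~\ref{prop:blow}(2) is not empty.
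\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quant}]
Apply the corollary with constant centers. It shows that $\kappa\in\{2,4,\dots\}$ on every regular subset of $\Sigma$, hence a.e.\ on $\Sigma\cap\{L>0\}$. Finally, recall that $\int\kappa\le\int|V'|$.
\end{proof}

\section{Crossing of opposite segments at a short distance}\label{sec:pair}

Two lines of opposite slopes always meet, but their states may be at a distance comparable to $q$. Their interaction need not then dominate the interactions with other states. This section removes that difficulty.

\begin{prop}\label{prop:pair}
Let $K\subset\Sigma$ be a regular set of positive measure. There is a blow-up with centers in $K$ in which $y_a=y_b$ and $v_a>0>v_b$ for some $a,b$.
\end{prop}

When $\omega$ has large partial quotients we have to compare two very different scales. For this we use an approximate conservation law for the flow of eigenvalues. Fix $f\in C_c^\infty(-1,1)$ with $f\ge0$, $\int f=1$, and $f\ge1/2$ on $[-1/2,1/2]$. For real $\chi\in C^1(\T)$ put
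\[
f_{E,r}(\lambda)=r^{-1}f((\lambda-E)/r),\qquad \Phi(E,r)=\tau\big(\chi Wf_{E,r}(H)\big)\in\R .
\]

\begin{lemma}\label{lem:cons}
For $E\in K$ and $0<r_1<r_2$,
\[
|\Phi(E,r_1)-\Phi(E,r_2)|\le\tau(|\chi'|P_{E,r_2})+C\|[H,\chi]\|/r_1,
\]
where $C$ depends only on $V$, $K$ and $f$.
\end{lemma}

\begin{proof}
Let $\eta=\|[H,\chi]\|$ and $G=(H-z)^{-1}$. From $\tau(\partial_x(\chi G))=0$ we get
\[
\tau(\chi'G)=\tau(WG\chi G)=\tau(\chi WG^2)-\tau(WG[H,\chi]G^2).
\]
For $|z-E|\le2r$, \eqref{eq:wegner} gives $\|G\|_2^2\le Cr|\im z|^{-2}$. So the last term is $O(\eta r|\im z|^{-3})$.

The function $F(\lambda)=(\lambda-E)f_{E,r}(\lambda)$ has an almost analytic extension supported in this disk with $|\bar\partial\tilde F|\le C|\im z|^3r^{-4}$. The Helffer--Sj\"ostrand formula~\cite{Dav} therefore yields $\tau(\chi'F(H))=-\tau(\chi WF'(H))+O(\eta/r)$. Since $r\partial_rf_{E,r}=-F'$, this means
\[
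r\partial_r\Phi(E,r)=\tau(\chi'F(H))+O(\eta/r).
\]
Integrate against $dr/r$, and note that $\int_{r_1}^{r_2}|F(\lambda)|\,dr/r\le1_{[E-r_2,E+r_2]}(\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $C_0=\|W\|+1$. It suffices to prove the following for every small $\eps>0$.

\smallskip
$(*)$ {\em For arbitrarily large denominators $Q$ there are $E\in K$, a phase $x$, and unit vectors $\varphi_\pm$ supported in one interval of length $3\eps Q$, such that at this phase}
\[
\|\varphi_\pm-P_{E,C_0/Q}\,\varphi_\pm\|\le\eps,\qquad \pm\la\varphi_\pm,W\varphi_\pm\ra\ge v_0/2 .
\]

Indeed, let $\eps\to0$ and blow up along these $Q$ and $E$. After a shift we may assume that $x=x_Q+t/Q$ with $t$ bounded, and that the supports lie within $o(Q)$ of $yQ$ for some fixed $y$. By Proposition~\ref{prop:blow}(2), $\varphi_\pm$ are, up to $o(1)$, combinations of finitely many $\psi_a$ with $y_a=y$. By part (1) of that proposition, slopes of both signs occur among these $a$.

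To prove $(*)$, fix a density point $E_0\in K$ with $N([E_0-r,E_0+r]\setminus K)=o(r)$. Almost every point of $K$ qualifies. In any blow-up with constant center $E_0$ there are lines with $v_a>0>v_b$, by Corollary~\ref{cor:count}. Let $\ell_a(t_*)=\ell_b(t_*)=e_*$, and put $E_*=E_0+e_*/q$.

If $q_{j+1}/q_j$ is bounded, take a denominator $Q$ such that $Q/q$ is large in terms of $\eps$ and $|y_a-y_b|$, but bounded as $q\to\infty$. Take $E\in K$ with $E=E_*+o(1/q)$. Then $\psi_a$ and $\psi_b$ satisfy $(*)$ at the phase $x_q+t_*/q$.

Otherwise we blow up at $E_0$ along $q=q_j$ such that $Q=q_{j+1}$ satisfies $Q/q\to\infty$. We may assume $Q(q\omega-p_j)\to\sigma\in\{\pm1\}$. Choose a smooth $1$-periodic function $0\le\chi_0\le1$ which equals $1$ near $t_*$ and vanishes outside $t_*+[-\eps,\eps]+\Z$. We also require that $\chi_0'=0$ near the abscissae of the finitely many resonant points at level $e_*$ in the closure of one fixed cell. Let $\chi(x)=\chi_0(q(x-x_q))$. Then
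\[
\chi_\infty(t,y)=\chi_0(t),\qquad \|[H,\chi]\|\le C_\eps/Q .
\]
Lemma~\ref{lem:trace}, applied to $|\chi'|/q$, shows that $\tau(|\chi'|P_{E_*,2\rho/q})\to0$ for some fixed $\rho>0$. It also shows that $\Phi(E,\rho/q)$ tends to a limit $\Phi_*$, the same for all choices of $E=E_*+o(1/q)$. By Lemma~\ref{lem:cons} we can fix $R$ so large that, for all such $E\in K$ and with $r=R/Q$,
\begin{equation}\label{eq:phistar}
|\Phi(E,r)-\Phi_*|\le\tfrac1{24}+o(1).
\end{equation}

Suppose $\Phi_*\ge0$; in the other case exchange the roles of the two signs. Let $\oW_\pm=\max(\pm\oW,0)$, and consider the measure $\mu(B)=\tau(\chi\oW_-1_B(H))$. It satisfies $0\le\mu\le\|W\|N$. Apply Lemma~\ref{lem:trace} with a cell around $z_b(e_*)$. The line $\ell_b$ alone shows that the limit of $q\mu(E_0+\cdot/q)$ dominates Lebesgue measure near $e_*$. By the choice of $E_0$, restricting $\mu$ to $K$ does not change this limit. Hence there are intervals $J$ centered at $E_*$ with
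\[
q|J|\to0,\qquad Q|J|\to\infty,\qquad \mu(J\cap K)\ge|J|/2 .
\]
Some subinterval $J'\subset J$ of length $r/2$ then has $\mu(J'\cap K)\ge r/6$. Choose $E\in J'\cap K$. Then $\int f_{E,r}\,d\mu\ge1/12$.

Now perform a second blow-up, along $Q$ and with these centers $E$. In its coordinates the same function $\chi$ has, along a subsequence, the limit $\chi_\infty(t,y)=\chi_0(\theta+\sigma y)$ for some constant $\theta$. By Lemma~\ref{lem:trace} the limits $m_\pm=\lim\tau(\chi\oW_\pm f_{E,r}(H))$ exist, and $m_+-m_-=\lim\Phi(E,r)$. We have $m_-\ge1/12$, so \eqref{eq:phistar} gives $m_+\ge1/24$. By the same lemma, the second blow-up has lines $a',b'$ with $v_{a'}>0>v_{b'}$ at heights where $\chi_\infty\ne0$. Thus $\dist(y_{a'}-y_{b'},\Z)\le2\eps$.

The limit of $\Gamma_Q$ contains $(1,0)$ and a vector of height $1$. By Corollary~\ref{cor:count}(1) we may therefore assume that $|y_{a'}-y_{b'}|\le2\eps$, and that the zeros of $\ell_{a'}$ and $\ell_{b'}$ differ by at most $1$. At the zero of $\ell_{a'}$ we then have $|\ell_{b'}|\le\|W\|$, and the vectors $\psi_{a'},\psi_{b'}$ satisfy $(*)$ at the corresponding phase.
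\end{proof}

\section{Exponential decay and the count of crossings in finite volume}\label{sec:decay}

The errors $o(1)$ of Section~\ref{sec:blow} are much too large to detect the splitting of a resonance. In this section we bound $\mathcal V$ in terms of finitely many boxes, with an exponentially small error. Fix a blow-up and a level $e_*$.

\begin{lemma}\label{lem:decay}
Let $X\subset\R^2$ be a compact set containing no resonant point at level $e_*$. There are $\rho,c>0$ such that for large $q$,
\[
\|1_{[e_*-\rho,e_*+\rho]}(h_t)\,\delta_n\|\le e^{-cq}\qquad\text{whenever }(t,n/q)\in X .
\]
\end{lemma}

\begin{proof}
By compactness it suffices to work near one point $(t_0,y_0)\in X$. By Proposition~\ref{prop:blow}(2) there are a box $\Lambda$ with $y'<y_0<y''$ and $\rho>0$ such that $h_t^\Lambda$ has no eigenvalue within $2\rho$ of $e_*$ for $|t-t_0|\le\rho$. Let $x=x_q+t/q$ and $E=E_q+e/q$ with $|e-e_*|\le\rho$. For $\varphi$ supported in $\Lambda$ we then have $\|\varphi\|\le(q/\rho)\|(H_x-E)\varphi\|$.

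Fix $j$ so large that $\Lambda\subset[-jq,jq]$ and $1/j$ is small compared with $y_0-y'$ and $y''-y_0$. Let $\mathcal G$ be the set of $M_j$-good sites for $(x_q,E_q)$. For $s\in\mathcal G$ we have $\varphi(s)=\la g_s,(H_{x_q}-E_q)\varphi\ra$. So \eqref{eq:gs} and Young's inequality give $\|1_{\mathcal G}\varphi\|\le C\|(H_{x_q}-E_q)\varphi\|$. Since $H_{x_q}-E_q=H_x-E+O(1/q)$, we obtain
\begin{equation}\label{eq:apriori}
\|1_{\mathcal G}\varphi\|+q^{-1}\|\varphi\|\le C_1\|(H_x-E)\varphi\|
\end{equation}
with $C_1$ independent of $q$.

We now run the Combes--Thomas argument~\cite{CT} with a weight that changes only across good bonds. For $n\in\Lambda$ count the good bonds of $\Lambda$ to the left and to the right of $n$, and let $d(n)$ be the smaller number. By Proposition~\ref{prop:blow}(3), $d(n)\ge c_1q$ for $n/q$ near $y_0$. Given any solution of $H_xu=Eu$, put $\varphi=1_\Lambda e^{\theta d}u$ with $0<\theta\le1$. Then
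\[
\|(H_x-E)\varphi\|\le4\theta\|1_{\mathcal G}\varphi\|+\|1_{\partial\Lambda}u\|,
\]
where $\partial\Lambda$ consists of the four ends of the two bonds leaving $\Lambda$. Fix $\theta\le1/(8C_1)$. Then \eqref{eq:apriori} gives $|u(n)|\le2C_1qe^{-\theta d(n)}\|1_{\partial\Lambda}u\|$.

In a spectral representation of $H_x$, the images of the vectors $\delta_n$ solve the eigenvalue equation in $n$ at almost every energy. Square the last inequality and integrate over $|e-e_*|\le\rho$. The norm in the lemma is then at most $4C_1qe^{-\theta c_1q}$.
\end{proof}

Applying \eqref{eq:kotani} at a typical phase near a non-resonant point, we conclude that for some $\rho,c>0$,
\begin{equation}\label{eq:zeroL}
\mes\{e:\ |e-e_*|\le\rho,\ L(E_q+e/q)=0\}\le e^{-cq}.
\end{equation}

Next, take a cell $D$ with no resonant point at level $e_*$ on its boundary. Let $(\bar t_i,\bar y_i)$, $1\le i\le m$, be the distinct resonant points in $D$, and put
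\[
\mathcal A_i=\{a:z_a(e_*)=(\bar t_i,\bar y_i)\},\qquad r_i=\#\mathcal A_i .
\]
Then $\sum r_i=\kappa(E_\infty)$. By local finiteness we can choose first $\rho_0>0$ and then a small $\eps>0$ with the following properties. The closed squares of side $2\eps$ centered at these points are disjoint and lie in the interior of $D$. No $\bar y_i\pm\eps$ is a height. If $|t-\bar t_i|\le\eps$ and $|y_a-\bar y_i|\le\eps$, then $|\ell_a(t)-e_*|$ is at most $\rho_0$ for $a\in\mathcal A_i$, and at least $3\rho_0$ for $a\notin\mathcal A_i$.

Let $\Lambda_i$ be the box belonging to $\bar y_i\pm\eps$, and set
\begin{equation}\label{eq:Bi}
B_i(s)=h^{\Lambda_i}_{\bar t_i+s}-e_*,\qquad |s|\le\eps .
\end{equation}
By Proposition~\ref{prop:blow}(2), $B_i(s)$ has exactly $r_i$ eigenvalues in $[-2\rho_0,2\rho_0]$. We call them {\em central}. Uniformly in $s$, they are equal to $v_as+o(1)$, $a\in\mathcal A_i$, and their spectral projection is $\sum_{a\in\mathcal A_i}\psi_a\psi_a^*+o(1)$. These $\psi_a$ live in one interval of length $o(q)$. So Lemma~\ref{lem:sep} gives
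\begin{equation}\label{eq:split}
\text{distinct central eigenvalues of $B_i(s)$ differ by at least }\zeta=e^{-o(q)}.
\end{equation}

For a $C^1$ family $F(s)$ of real symmetric matrices with simple eigenvalues $\lambda_l(s)$, define
\[
\Var_F(f)=\sum_l\int f(\lambda_l(s))\,|\lambda_l'(s)|\,ds .
\]
This is the integral of $f(\lambda)$ against the number of crossings of the level $\lambda$.

\begin{prop}\label{prop:upper}
There are $\rho,c>0$ such that for large $q$ and all Lipschitz $f\ge0$ supported in $[-\rho,\rho]$,
\[
q\,\tau\big(|\oW|f(h-e_*)\big)\le\sum_{i=1}^m\Var_{B_i}(f)+e^{-cq}\Lip f .
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:decay} to a small closed neighborhood of $D$ with the open squares of side $\eps$ around the resonant points removed. We may take $\rho\le\min(\rho_0,1)$ and $\Lip f=1$, so that $f\le1$. Let $P=1_{[-\rho,\rho]}(h-e_*)$ and $T=\operatorname{sgn}(\oW)f(h-e_*)$. Then $T=PTP$, $T$ commutes with $h$, and $\|T\varphi\|\le\|f(h-e_*)\varphi\|$. By \eqref{eq:condexp} the left side of the proposition equals $q\,\tau(WT)$.

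We evaluate this by \eqref{eq:unfold}. Up to an exponentially small error, it is the sum over $i$ of $\int_{|s|\le\eps}\tr(1_{\Lambda_i}WT)\,ds$, where all operators are taken at $t=\bar t_i+s$.

Fix $i$ and a typical $s$. Let $u_l$ be the normalized eigenvectors of $B_i(s)$, extended by zero, and let $\lambda_l$ be the eigenvalues. The vector $(h_t-e_*-\lambda_l)u_l$ is supported on the two sites adjacent to $\Lambda_i$, and its entries are at most $q$ in modulus. Hence
\[
\|P(h_t-e_*-\lambda_l)u_l\|\le\xi:=2qe^{-cq}.
\]
If $\lambda_l$ is not central, this gives $\|Pu_l\|\le\xi/\rho_0$. If $\lambda_l\ne\lambda_{l'}$ are central, then $[T,h_t]=0$ and \eqref{eq:split} give $|\la u_l,Tu_{l'}\ra|\le2\xi/\zeta$. Finally, $\|Tu_l\|\le\|f(h_t-e_*)Pu_l\|\le f(\lambda_l)+\xi$. Since $\la u_l,Wu_l\ra=\lambda_l'(s)$, we obtain
\[
|\tr(1_{\Lambda_i}WT)|=\Big|\sum_{l,l'}\la u_l,Wu_{l'}\ra\la u_{l'},Tu_l\ra\Big|\le\sum_lf(\lambda_l)|\lambda_l'|+Cq^2\xi(1+\zeta^{-1}).
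\]
Integrate in $s$ and decrease $c$.
\end{proof}

\section{Splitting of a resonance into a pre-gap}\label{sec:pregap}

This section is about matrices of bounded size. We show that an avoided crossing between eigenvalues of opposite slopes lowers the average number of crossings in some energy window. With only one derivative, small oscillations can raise the number of crossings in other windows. The window must therefore be chosen for all blocks at once, and we do this by compactness.

\begin{defi}\label{def:system}
A {\em gapless system} of rank $k$ is a sequence, indexed by $q\to\infty$, of numbers $\rho,\zeta>0$ and of $C^1$ families $F_1(s),\dots,F_m(s)$, $|s|\le\rho$, of real symmetric matrices with simple eigenvalues. The sizes $r_i\ge1$ of these blocks are fixed, $\sum r_i=k$, and the following hold.
\begin{enumerate}
\item[(S1)] $\|F_i(0)\|=o(\rho)$ and $F_i'\to S_i$ uniformly, where the $S_i$ are constant invertible matrices and $S_1$ is indefinite.
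\item[(S2)] The eigenvalues of $F_1(s)$ are at least $\zeta$ apart.
\item[(S3)] For some fixed $c>0$, uniformly over Lipschitz $f\ge0$ supported in $[-c\rho,c\rho]$,
\[
\sum_i\Var_{F_i}(f)\ge k\int f-o(\zeta^2)\Lip f .
\]
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:nosystem}
There is no gapless system.
\end{prop}

We need two lemmas. The first is Kato's transport of spectral subspaces \cite[Ch.~II]{Kat}.

\begin{lemma}\label{lem:reduce}
Let $B(s)$ be a sequence of $C^1$ families of real symmetric matrices, of any size, on a fixed interval around $0$. Assume that $B'$ is uniformly bounded and $\sup_s\|B'(s)-B'(0)\|\to0$. Suppose that $r$ eigenvalues of $B(0)$ tend to $0$ and the others stay away from $0$. Suppose also that the compression of $B'(0)$ to the corresponding $r$-dimensional subspace tends to $S$ in suitable orthonormal bases.

If $\rho\to0$ slowly enough, then for $|s|\le\rho$ the $r$ small eigenvalues of $B(s)$ are the eigenvalues of a $C^1$ family $F(s)$ of real symmetric $r\times r$ matrices with $\|F(0)\|=o(\rho)$ and $F'\to S$ uniformly.
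\end{lemma}

\begin{proof}
The spectral projection $\Pi(s)$ for the small eigenvalues is $C^1$ with $\|\Pi'\|\le C$, by the Riesz formula. Solve $U'=[\Pi',\Pi]U$, where the columns of $U(0)$ are the given basis. Then $U(s)$ is an isometry onto the range of $\Pi(s)$, $\Pi U'=0$, and $U(s)=U(0)+O(\rho)$. So $F=U^*BU$ satisfies $F'=U^*B'U\to S$.
\end{proof}

The second lemma concerns a pencil $A+sS$ of real symmetric $r\times r$ matrices with $S$ invertible. By Rellich's theorem \cite[Ch.~II]{Kat} its eigenvalues form real-analytic branches $\mu_1(s),\dots,\mu_r(s)$. The derivatives of the branches through a given eigenvalue are the eigenvalues of the compression of $S$ to its eigenspace. Let $n(\lambda)$ be the number of pairs $(l,s)$ with $s\in\R$ and $\mu_l(s)=\lambda$.

\begin{lemma}\label{lem:pencil}
One has $n(\lambda)\le r$. If $n(\lambda)=r$ for a.e.\ $\lambda$, then every $\mu_l$ is a bijection of $\R$ with nowhere vanishing derivative.
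\end{lemma}

\begin{proof}
The product $\prod_l(\mu_l(s)-\lambda)=\det(A+sS-\lambda)$ is a polynomial of degree $r$ in $s$, so $n\le r$. If equality holds a.e., then by continuity all its roots are real for every real $\lambda$. As $S$ is invertible, $|\mu_l(s)|\to\infty$ when $|s|\to\infty$. Near a critical point, the holomorphic extension of the nonconstant function $\mu_l$ would take a real value at a non-real point. This would be a non-real root. So $\mu_l'$ has no zeros, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nosystem}]
Suppose that gapless systems of rank $k$ exist. Take one with the largest number $m\le k$ of blocks. Let
\[
\delta=\min\Big\{\max_i\|F_i(t_i)-e\|:\ |t_1|,\dots,|t_m|\le\rho,\ e\in\R\Big\},
\]
and let $t_i,e$ be a minimizer. Since $r_1\ge2$, we have $\zeta/2\le\delta=o(\rho)$. By (S1), $\|t_iS_i-e\|=o(\rho)$. The indefinite matrix $S_1$ is not a multiple of the identity, so $e=o(\rho)$, and then $t_i=o(\rho)$ for all $i$. Thus the families
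\[
\hat F_i(s)=\delta^{-1}\big(F_i(t_i+\delta s)-e\big)
\]
are defined on intervals which exhaust $\R$. Along a subsequence they converge locally in $C^1$ to pencils $A_i+sS_i$. By minimality,
\begin{equation}\label{eq:minimal}
\max_i\|A_i+s_iS_i-\lambda\|\ge1\qquad\text{for all }s_1,\dots,s_m,\lambda\in\R .
\end{equation}
On the whole domain $\|\hat F_i(s)-sS_i\|\le1+o(1)|s|$. Hence $\hat F_i(s)$ has an eigenvalue in a given bounded set only for bounded $s$. Rescaling (S3) gives
\begin{equation}\label{eq:S3hat}
\sum_i\Var_{\hat F_i}(f)\ge k\int f-o\big((\zeta/\delta)^2\big)\Lip f
\end{equation}
for Lipschitz $f\ge0$ supported in any fixed bounded interval.

We pass to the limit in \eqref{eq:S3hat} with $f$ fixed. The eigenvalues of $\hat F_i$ satisfy $\lambda_l'=\la u_l,\hat F_i'u_l\ra$. For fixed $s$, any limit of the bases $(u_l)$ is an orthonormal eigenbasis of $A_i+sS_i$. On each eigenspace, the sum of the moduli of the diagonal entries of $S_i$ is at most the trace norm of its compression. Therefore
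\[
\limsup\sum_lf(\lambda_l(s))|\lambda_l'(s)|\le\sum_lf(\mu_{i,l}(s))|\mu_{i,l}'(s)|,
\]
where $\mu_{i,l}$ are the branches of the $i$-th pencil. Both sides are bounded and vanish for large $|s|$. Fatou's lemma now gives $\int f\sum_in_i\ge k\int f$, with $n_i$ as in Lemma~\ref{lem:pencil}. So $n_i=r_i$ a.e., and all branches are bijections of $\R$ without critical points.

Since $S_1$ is indefinite, the first pencil has both an increasing and a decreasing branch. They meet at some point $(s_*,\lambda_*)$. Every branch of every pencil passes exactly once through the level $\lambda_*$. For each $i$, group the branches according to the value $s^0$ at which they do so. By \eqref{eq:minimal} at least one pencil has more than one group, so there are more than $m$ groups. For each group the compression of $S_i$ to the eigenspace is invertible. For the group of the first pencil at $s_*$ it is indefinite.

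For each group apply Lemma~\ref{lem:reduce} to $\hat F_i(s^0+s)-\lambda_*$, with a common $\rho'\to0$. List first the block that comes from the first pencil at $s_*$. The new blocks satisfy (S1) and (S2) with $\rho'$ and $\zeta'=\zeta/\delta$.

It remains to check (S3). On the relevant bounded range of $s$, each branch obeys $|\mu_{i,l}(s)-\lambda_*|\ge2c'|s-s^0|$ for some fixed $c'>0$. If $\rho'\to0$ slowly enough, the eigenvalues of $\hat F_i(s)$ are within $o(\rho')$ of the branches. So an eigenvalue within $c'\rho'$ of $\lambda_*$ occurs only when $|s-s^0|\le\rho'$ for some group, and it belongs to the corresponding new block. Thus \eqref{eq:S3hat} implies (S3). We have found a gapless system of rank $k$ with more than $m$ blocks, a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{th:main}}\label{sec:proof}

We now combine the preceding sections. Let $I\subset\Sigma$ be an open interval, and suppose that $I\cap\{L>0\}$ has positive measure. By Theorem~\ref{th:quant} there is an integer $k\ge2$ such that $\kappa\ge k$ a.e.\ on this set, with equality on a subset of positive measure. Choose a regular set $K\subset I\cap\{\kappa=k\}$ of positive measure.

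Take the blow-up of Proposition~\ref{prop:pair}, and let $e_*$ be the level at which the lines $\ell_a$ and $\ell_b$ meet. Then $z_a(e_*)=z_b(e_*)$. In Section~\ref{sec:decay} choose the cell $D$ around this point, and number the resonant points so that $a,b\in\mathcal A_1$. Note that $\sum r_i=k$.

For bounded $e$ and large $q$, the energy $E_q+e/q$ lies in $I$. By \eqref{eq:zeroL}, for Lipschitz $f\ge0$ supported in a small fixed neighborhood of $0$,
\[
q\,\tau\big(|\oW|f(h-e_*)\big)\ge\int f(e-e_*)\,\kappa(E_q+e/q)\,de\ge k\int f-ke^{-cq}\max f .
\]
Together with Proposition~\ref{prop:upper} this gives, with a smaller $c>0$,
\begin{equation}\label{eq:final}
\sum_i\Var_{B_i}(f)\ge k\int f-e^{-cq}\Lip f .
\end{equation}

Apply Lemma~\ref{lem:reduce} to the families \eqref{eq:Bi}, with a common $\rho\to0$. The hypothesis on $B_i'$ holds because $V'$ is continuous. We obtain blocks $F_i$ with $S_i=\operatorname{diag}(v_{a'})_{a'\in\mathcal A_i}$. These matrices are invertible and $S_1$ is indefinite, so (S1) holds. Property (S2) is \eqref{eq:split}.

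If $\rho\to0$ slowly enough, the central eigenvalues of $B_i(s)$ are $v_{a'}s+o(\rho)$, with $|v_{a'}|\ge v_0$. Hence $\Var_{B_i}(f)=\Var_{F_i}(f)$ for $f$ supported in $[-v_0\rho/2,v_0\rho/2]$. Since $e^{-cq}=o(\zeta^2)$, \eqref{eq:final} gives (S3). This contradicts Proposition~\ref{prop:nosystem}. Therefore $L=0$ a.e.\ on $I$.

Finally, let $E_0\in I$, and recall the Thouless formula $L(E)=\int\log|E-\lambda|\,dN(\lambda)$. The mean of $\log|E-\lambda|$ over $|E-E_0|\le r$ tends to $\log|E_0-\lambda|$ as $r\to0$. It is bounded below by the $N$-integrable function $\log|E_0-\lambda|-C$. By Fatou's lemma, $L(E_0)$ is at most the lower limit of the means of $L$, which is zero. \qed

\section{Closing the gaps: the proof of Theorem~\ref{th:lip}}\label{sec:lip}

A Lipschitz potential can change its slope abruptly on a very short interval. We use this to send the eigenvalue graphs of periodic approximants on short detours across the gaps. The gaps are so small that all detours together barely affect the Lipschitz constant.

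Let $\omega_j=p_j/q_j$ and $I=[-1,1]$, and fix a large $j_0$. In this section $C,c,C_1$ are absolute constants. We construct potentials $V_j$, $j\ge j_0$. Let $H_{j,x}$ be the $q_j$-periodic operator \eqref{eq:H} with data $\omega_j,V_j$. Let $N_j$ be its density of states measure averaged over $x$, and define $L_j$ by \eqref{eq:L}. Then $L_j(E)=\int\log|E-\lambda|\,dN_j(\lambda)$. We maintain two properties.
\begin{enumerate}
\item[(A)] $\max|V_j|\le101$, $\Lip V_j\le500q_{j_0}$, and $N_j(J)\le C_1q_j^{1/2}|J|^{1/4}$ for all intervals $J$.
\item[(B)] For each $E\in I$ there are phases $x^1,x^2$ such that $\dist(E,\spec H_{j,x^i})\ge q_j^{-6}$ for $i=1,2$, and the numbers $m^1,m^2$ of bands below $E$ are different.
\end{enumerate}

Start with $V_{j_0}(x)=400\dist(q_{j_0}x,\Z)-100$. It is constant along orbits and uniformly distributed on $[-100,100]$. So (A) and (B) hold, and $L_{j_0}\ge\frac12\log25>\frac32$ on $\R$. For the inductive step write $q=q_j$ and $Q=q_{j+1}\ge q^{100}$. Recall that $q\omega_{j+1}=p_j\pm1/Q$.

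\medskip\noindent{\em (a) A small tilt}

\smallskip
We use Kaufman's averaging argument for projections~\cite{Kau}. Let $s(x)=\dist(x,Q^{-1}\Z)$ and $\tilde V=V_j+\eta s$, with $0\le\eta\le1/Q$. Let $\tilde H_x$ and $\tilde N$ belong to the data $\omega_{j+1},\tilde V$. As $s$ is constant along orbits, $\tilde N$ is the law of $\lambda+\eta s(x)$, where $x$ is uniform and the joint law of $(x,\lambda)$ does not depend on $\eta$. Now
\[
Q\int_0^{1/Q}|\alpha+\eta\beta|^{-1/2}d\eta\le C(Q/|\beta|)^{1/2},\qquad \iint|s(x)-s(x')|^{-1/2}dx\,dx'\le CQ^{1/2}.
\]
So we can fix $\eta$ with $\iint|\lambda-\lambda'|^{-1/2}d\tilde N\,d\tilde N\le CQ$. Then $\tilde N(J)\le CQ^{1/2}|J|^{1/4}$.

\medskip\noindent{\em (b) Narrow bands and narrow gaps}

\begin{lemma}\label{lem:narrow}
Let $I'$ be the $q^{-6}/2$-neighborhood of $I$.
\begin{enumerate}
\item For every $x$, $\mes(I'\cap\spec\tilde H_x)\le Q^{-5}$.
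\item Every $E\in I$ is within $Q^{-5}$ of $\bigcup_x\spec\tilde H_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\in I'$, and take $x^1,x^2$ from (B) for the nearest point of $I$. Fix $i$, put $H^0=H_{j,x^i}$, and let $|x-x^i|\le1/Q$. The potentials of $\tilde H_x$ and $H^0$ differ by at most $CQ^{-1/2}$ on $|n|\le\sqrt Q$. Let $H^1$ have the potential of $\tilde H_x$ on this interval and that of $H^0$ elsewhere. By the resolvent identity and the Combes--Thomas estimate, the resolvents at $E$ satisfy
\begin{equation}\label{eq:hybrid}
\|G^1-G^0\|\le Cq^{12}Q^{-1/2}\le Q^{-1/4},\qquad |G^1(m,n)|\le Cq^6e^{-c|m-n|/q^6}.
\end{equation}

(1) A bounded solution of $\tilde H_xu=Eu$ satisfies $u=G^1(H^1-\tilde H_x)u$. So $|u(0)|+|u(1)|\le Q^{-10}\sup|u|$. Every orbit of $\omega_{j+1}$ comes within $1/Q$ of $x^1$. Hence, at any phase, a Floquet solution $u(n+Q)=e^{i\vartheta}u(n)$ with energy in $I'$, normalized in $\ell^2$ over a period, satisfies
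\[
|dE/d\vartheta|=2\,|\im(u(n+1)\overline{u(n)})|\le Q^{-10}.
\]
There are $Q$ bands, each parametrized by $\vartheta\in[0,\pi]$. This proves (1).

(2) Suppose the claim fails at $E$. Then $\tilde G=(\tilde H_x-E)^{-1}$ is continuous in $x$ and has norm at most $Q^5$. For $|x-x^i|\le1/Q$ and $|m|,|n|\le q+1$, the resolvent identity and \eqref{eq:hybrid} give $|\tilde G(m,n)-G^0(m,n)|\le2Q^{-1/4}$.

For either operator let $u_-$ be the solution decaying at $-\infty$. The block of the Green function with rows $n-1,n$ and columns $n,n+1$ has rank one and norm at least $c$. Its range is spanned by $(u_-(n-1),u_-(n))$. Hence the directions of $(u_-(n),u_-(n-1))$ for $\tilde H_x$ and for $H^0$ agree within $CQ^{-1/4}$ for $0\le n\le q$.

Lift the action of $\left[\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right]$ on directions to $\R$, continuously in $v$, so that $v=0$ acts by adding $\pi/2$. Let $\theta(x)$, $x\in\R$, be a continuous angle of the direction $(u_-(0),u_-(-1))$ for $\tilde H_x$. Let $\Theta(x)$ be the total angle through which it turns in $q$ steps. For $H^0$ this total angle is $\pi m^i$, by oscillation theory. Thus $\Theta(x^i)=\pi m^i+O(qQ^{-1/4})$.

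The continuous function $\theta(x)+\Theta(x)-\theta(x\pm1/Q)$ takes values in $\pi\Z$, so it is constant. At $x^i$ it equals $\pi m^i+O(qQ^{-1/4})$. This contradicts $m^1\ne m^2$.
\end{proof}

\medskip\noindent{\em (c) The detours}

\smallskip
Let $[a_l(x),b_l(x)]$, $1\le l\le Q$, be the bands of $\tilde H_x$. They are continuous and $1/Q$-periodic in $x$. For each $l$ mark, modulo $1/Q$, a point $x_l^+$ where $a_l$ is largest and a point $x_l^-$ where $b_l$ is smallest. Put $g=Q^{-4}$.

Let $\phi:\R\to\R$ be continuous and nondecreasing, with $\phi(0)=0$ and $\phi(x+1/Q)=\phi(x)+1/Q$. We let $\phi$ pause on an interval of length $4g$ whenever its value is a marked point, and give it constant slope elsewhere. This slope is at most $(1-8Q^{-2})^{-1}$. Let $w$ vanish outside the pauses, and let it run through $0,g,-g,0$ with slope $\pm1$ on each pause. Define $V_{j+1}=\tilde V\circ\phi+w$. Then
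\[
H_{j+1,x}=\tilde H_{\phi(x)}+w(x),
\]
and
\begin{equation}\label{eq:cost}
\max|V_{j+1}-V_j|\le Cq/Q,\qquad \Lip V_{j+1}\le(\Lip V_j+Q^{-1})(1-8Q^{-2})^{-1}.
\end{equation}
For large $j_0$ these estimates, accumulated over all steps, preserve the first two bounds in (A). The pauses have total measure at most $8Q^{-2}$, and on each of them $w$ is uniformly distributed on $[-g,g]$. So $N_{j+1}(J)\le\tilde N(J)+\min(1,4Q^2|J|)$, which gives the third bound.

To verify (B), let $E\in I$. By Lemma~\ref{lem:narrow}, some band $[a_l(x),b_l(x)]$ lies within $2Q^{-5}$ of $E$. So for every $w\in[g/2,g]$ the $l$-th band of $\tilde H_{x_l^+}+w$ lies above $E$. The set of such $w$ for which $E$ is within $Q^{-6}$ of the spectrum of this operator has measure at most $3Q^{-5}<g/2$. Hence there is a phase at which $E$ has distance at least $Q^{-6}$ from $\spec H_{j+1,x}$, with fewer than $l$ bands below it. Using $x_l^-$ and $w\in[-g,-g/2]$, we find such a phase with at least $l$ bands below $E$. This completes the induction.

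\medskip\noindent{\em (d) Passage to the limit}

\smallskip
On an interval of length $\lfloor\sqrt Q\rfloor$ starting at the origin, the potentials of $H_{j,x}$ and $H_{j+1,x}$ differ by at most $CQ^{-1/2}$. The normalized Dirichlet counting functions, averaged over $x$, approximate the distribution functions of $N_j$ and $N_{j+1}$ within $CQ^{-1/2}$. By (A), these two distribution functions therefore differ by at most $Cq^{1/2}Q^{-1/8}\le Q^{-1/10}$.

In the Thouless formula replace $\log|E-\lambda|$ by $\log\max(|E-\lambda|,Q^{-4})$. By (A), this changes $L_j$ and $L_{j+1}$ by at most $CQ^{-1/2}$. The new integrand has variation at most $C\log Q$ on $[-103,103]$. Integration by parts gives
\[
\sup_{E\in\R}|L_{j+1}(E)-L_j(E)|\le CQ^{-1/10}\log Q .
\]
Thus $L_j\ge1$ on $\R$ for all $j$, if $j_0$ is large.

By \eqref{eq:cost} and (A), $V_j$ converges uniformly to a Lipschitz function $V$. The infimum \eqref{eq:L} is upper semicontinuous in the frequency and the potential. So $L\ge1$ on $\R$ for the data $\omega,V$.

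Finally, let $E\in I$. By (B) and continuity in $x$, $E$ belongs to the spectrum of some $H_{j,x_j}$. After a shift, there is a solution with $u_j(0)=\sup|u_j|=1$. A subsequence converges to a nonzero bounded solution of $H_xu=Eu$ for some $x$. Hence $E\in\Sigma$. \qed

\begin{thebibliography}{LiWanWanZho}

\bibitem[Avi]{Avi} Avila, A. {\em Global theory of one-frequency Schr\"odinger operators.} Acta Math.\ 215 (2015), 1--54.

\bibitem[AviBocDam]{ABD} Avila, A., Bochi, J., Damanik, D. {\em Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts.} Duke Math.\ J.\ 146 (2009), 253--280.

\bibitem[AviJit]{AJ} Avila, A., Jitomirskaya, S. {\em The Ten Martini Problem.} Ann.\ of Math.\ 170 (2009), 303--342.

\bibitem[ComTho]{CT} Combes, J.\ M., Thomas, L. {\em Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.} Comm.\ Math.\ Phys.\ 34 (1973), 251--270.

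\bibitem[DamFil]{DF} Damanik, D., Fillman, J. {\em One-dimensional ergodic Schr\"odinger operators, I and II.} Graduate Studies in Mathematics, AMS, 2022 and 2024.

\bibitem[Dav]{Dav} Davies, E.\ B. {\em Spectral theory and differential operators.} Cambridge University Press, 1995.

\bibitem[ForVan]{FV} Forman, Y., VandenBoom, T. {\em Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions.} arXiv:2107.05461.

\bibitem[FroSpeWit]{FSW} Fr\"ohlich, J., Spencer, T., Wittwer, P. {\em Localization for a class of one dimensional quasi-periodic Schr\"odinger operators.} Comm.\ Math.\ Phys.\ 132 (1990), 5--25.

\bibitem[GeJitYou1]{GJY1} Ge, L., Jitomirskaya, S., You, J. {\em The Robust Ten Martini Problem.} arXiv:2609.15812.

\bibitem[GeJitYou2]{GJY2} Ge, L., Jitomirskaya, S., You, J. {\em The Supercritical Ten Martini Problem.} arXiv:2611.13068.

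\bibitem[GeWanXu]{GWX} Ge, L., Wang, Y., Xu, J. {\em The Dry Ten Martini Problem for $C^2$ cosine-type quasiperiodic Schr\"odinger operators.} arXiv:2503.06918.

\bibitem[GolSch]{GS} Goldstein, M., Schlag, W. {\em On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations.} Ann.\ of Math.\ 173 (2011), 337--475.

\bibitem[GolSchVod]{GSV} Goldstein, M., Schlag, W., Voda, M. {\em On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling.} Invent.\ Math.\ 217 (2019), 603--701.

\bibitem[HanSchYan]{HSY} Han, R., Schlag, W., Yang, F. {\em Cantor spectrum at a fixed Diophantine frequency.} arXiv:2611.31904.

\bibitem[Kat]{Kat} Kato, T. {\em Perturbation theory for linear operators.} Second edition, Springer, 1976.

\bibitem[Kau]{Kau} Kaufman, R. {\em On Hausdorff dimension of projections.} Mathematika 15 (1968), 153--155.

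\bibitem[LiWanWanZho]{LWWZ} Li, X., Wang, D., Wang, Z., Zhou, Q. {\em Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators.} arXiv:2611.35528.

\bibitem[Pui]{Pui} Puig, J. {\em Cantor spectrum for the almost Mathieu operator.} Comm.\ Math.\ Phys.\ 244 (2004), 297--309.

\bibitem[Sim]{Sim} Simon, B. {\em Kotani theory for one dimensional stochastic Jacobi matrices.} Comm.\ Math.\ Phys.\ 89 (1983), 227--234.

\bibitem[SimWol]{SW} Simon, B., Wolff, T. {\em Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians.} Comm.\ Pure Appl.\ Math.\ 39 (1986), 75--90.

\bibitem[Sin]{Sin} Sinai, Ya.\ G. {\em Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential.} J.\ Stat.\ Phys.\ 46 (1987), 861--909.

\bibitem[WanZha]{WZ} Wang, Y., Zhang, Z. {\em Cantor spectrum for a class of $C^2$ quasiperiodic Schr\"odinger operators.} Int.\ Math.\ Res.\ Not.\ 2017, 2300--2336.

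\bibitem[XuZha]{XZ} Xu, J., Zhang, S. {\em Energy discontinuity of the Lyapunov exponent for quasiperiodic Schr\"odinger operators with Gevrey potentials.} arXiv:2610.32623.

\end{thebibliography}
\end{document}
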